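# Critical well-posedness and large-data scattering for the modified Zakharov–Kuznetsov equation in three dimensions

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the three-dimensional modified Zakharov–Kuznetsov equation is locally well-posed for arbitrary data in the critical spaces $\dot B^{1/2}_{2,r}$, $r<\infty$, and globally well-posed for small data in $\dot B^{1/2}_{2,\infty}$. In the defocusing case, every $H^1$ solution scatters, with no smallness or symmetry assumption. In the focusing case, axisymmetric solutions scatter below the sharp ground-state threshold.

## 1. Introduction

We consider real-valued solutions of
$$u_t+\partial_x\Delta u+\sigma\,\partial_x(u^3)=0,\qquad u(0)=u_0,\qquad z=(x,y)\in\mathbb R\times\mathbb R^2,\tag{1}$$
with $\sigma=1$ (focusing) or $\sigma=-1$ (defocusing). The mass and energy are
$$M(u)=\int u^2,\qquad E(u)=\int \tfrac12|\nabla u|^2-\tfrac\sigma4u^4 .$$
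The scaling $u\mapsto\lambda u(\lambda^3t,\lambda z)$ preserves the $\dot H^{1/2}$ norm. Let $U(t)=e^{-t\partial_x\Delta}$. A global solution *scatters* in a space if $U(-t)u(t)$ converges in that space as $t\to\pm\infty$.

### Previous results

Grünrock [G1] proved local well-posedness of (1) in $H^s(\mathbb R^3)$ for $s>\frac12$, and global existence for small $H^1$ data. The best result known to us is that of Kinoshita [K], who proved global well-posedness for *small* data in $H^{1/2}(\mathbb R^3)$. Grünrock [G2] treated large data in critical Besov spaces for nonlinearities of degree at least four, and noted that his argument breaks down for (1).

For Zakharov–Kuznetsov equations, scattering has been studied for small data (for example [CoK]) and for the final-state problem [Seg]. We know of no scattering theorem for arbitrary large initial data in dimension two or higher. In one dimension such theorems hold for defocusing generalized KdV equations [D, FLPV]. They rest on Tao's one-dimensional monotonicity formula [T].

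### New results

The spaces $Z_r(I)$ and $Z=Z_2$ are defined in Section 3.

**Theorem 1.** Let $\sigma=\pm1$.

**(a)** Let $1\le r<\infty$ and $u_0\in\dot B^{1/2}_{2,r}(\mathbb R^3)$. There is a unique maximal solution $u\in C(I;\dot B^{1/2}_{2,r})$ of (1) that lies in $Z_r(J)$ for all compact $J\subset I$. It depends on $u_0$ in a locally Lipschitz way. If $\|u\|_{Z_r(I)}<\infty$, then $I=\mathbb R$ and $u$ scatters. The same statements hold in $H^s$ for every $s\ge\frac12$, with $r=2$.

**(b)** There is $\varepsilon_0>0$ such that all data with $\|u_0\|_{\dot B^{1/2}_{2,\infty}}\le\varepsilon_0$ have a global solution in $L_t^\infty\dot B^{1/2}_{2,\infty}$. It is unique in a small ball of $Z_\infty(\mathbb R)$ and is a Lipschitz function of $u_0$. If $u_0$ also belongs to one of the spaces in (a), with norm of any size, then $u$ scatters in that space.

**Theorem 2.** Let $\sigma=-1$ and $s\ge1$. For every $u_0\in H^s(\mathbb R^3)$ the solution is global, scatters in $H^s$, and satisfies
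$$\|u\|_{Z(\mathbb R)}+\|u\|_{L^4(\mathbb R;W^{1,4})}\le C(\|u_0\|_{H^1}).$$
For $\frac12\le s<1$, global existence and scattering hold on an open dense subset of $H^s$.

Let $Q$ be the positive radial $H^1$ solution of $-\Delta Q+Q=Q^3$ on $\mathbb R^3$. A function is *axisymmetric* if it depends only on $(x,|y|)$.

**Theorem 3.** Let $\sigma=1$, and let $u_0\in H^1(\mathbb R^3)$ be axisymmetric with
$$M(u_0)E(u_0)<M(Q)E(Q),\qquad \|u_0\|_2\|\nabla u_0\|_2<\|Q\|_2\|\nabla Q\|_2 .$$
Then the solution is global and scatters in $H^1$.

Theorem 1 extends the local theorem of [G1] and the small-data theorem of [K] to strictly larger critical spaces. In Theorems 2 and 3, global existence in $H^1$ already follows from [G1] and the conservation laws; the space-time bounds and scattering are new. The threshold in Theorem 3 is sharp, because the soliton $Q(x-t,y)$ does not scatter. We do not prove Theorem 3 without symmetry.

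### Method

The local theory uses mixed norms with $x$ outermost, in the spirit of [KPV, RV]. For scattering we follow the scheme of Kenig and Merle [KM], which reduces the problem to excluding a solution that is compact up to translations.

We exclude it with a virial identity in the transverse variable $y$. Related identities appear in [Sa] for KP equations and in [P] for the beam equation. Two difficulties arise: the transverse momentum contains $\partial_x^{-1}$ and is undefined on $H^1$, and the centre of the solution may wander in the $y$-plane.

We cut off the $x$-frequencies below $\kappa$. On a time interval of length $T$, we then use a vector field of size $O(\sqrt T)$ with divergence at least one along the trajectory. It comes from a covering lemma of Alberti, Csörnyei and Preiss [ACP]. The main errors are $\sqrt T\,(o(\kappa^{-1})+T\kappa)$, which is a small multiple of $T$ for a suitable $\kappa\sim T^{-1/2}$. This use of planar geometry was suggested by Serre's inequality for divergence-free positive tensors [Se].

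### Notation

The dual variable is $\zeta=(\xi,\eta)$, and $U(t)$ has symbol $e^{it\phi}$ with $\phi=\xi|\zeta|^2$. Fix an even $\chi\in C_c^\infty(-2,2)$ with $0\le\chi\le1$ and $\chi=1$ on $[-1,1]$, and let $\psi=\chi-\chi(2\,\cdot)$. For $N,K\in2^{\mathbb Z}$ put
$$P_N=\psi(|D|/N),\qquad \Pi_K=\psi(D_x/K).$$
Thus $\Pi_KP_N=0$ unless $K\le4N$. We set $\|f\|_{\dot B^s_{2,r}}=\|N^s\|P_Nf\|_2\|_{\ell^r}$, and realize elements of $\dot B^{1/2}_{2,r}$ as $f=\sum P_Nf$. Let
$$\mathcal DF(t)=\int_0^tU(t-t')\partial_xF(t')\,dt'.$$
A solution of (1) means a solution of $u=Uu_0-\sigma\mathcal D(u^3)$, understood after applying each $P_N$.

## 2. Linear estimates

The estimates in this section remain valid, with the same proofs, for slightly enlarged smooth cutoffs. The first is a localized form of the dispersive estimate in [LS].

**Lemma 4.** $\|U(t)\Pi_KP_N\|_{L^1\to L^\infty}\lesssim KN^2(1+KN^2|t|)^{-4/3}$.

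*Proof.* Put $\lambda=KN^2t$ and $k=K/N\le4$. The bound is trivial for $|\lambda|\le1$. Otherwise, rescaling writes the kernel as
$$cKN^2\iint e^{i\lambda(x'\xi+y'\cdot\eta+k^2\xi^3+\xi|\eta|^2)}a(\xi,\eta)\,d\eta\, d\xi,\qquad a=\psi(\xi)\,\psi\big(\sqrt{k^2\xi^2+|\eta|^2}\big).$$
The amplitudes $a$ form a bounded set in $C_c^\infty$. Stationary phase for the quadratic phase in $\eta$ shows that the double integral equals
$$\frac{i\pi}{\lambda}\int e^{i\lambda\Phi(\xi)}\,a\Big(\xi,-\frac{y'}{2\xi}\Big)\frac{d\xi}{\xi}+O(\lambda^{-2}),\qquad \Phi=x'\xi+k^2\xi^3-\frac{|y'|^2}{4\xi},$$
uniformly in $x',y',k$. The new amplitude vanishes unless $k^2+|y'|^2\sim1$. In that case $\Phi'''=6k^2+\frac32|y'|^2\xi^{-4}\sim1$ for $|\xi|\sim1$. Van der Corput's lemma gives a further factor $|\lambda|^{-1/3}$. ∎

Define the space-time norms
$$L_+=L_x^{16/7}L^{16}_{t,y},\qquad L_-=L_x^{16}L_{t,y}^{16/7},\qquad \|v\|_{Y_N}^2=N^{-3/2}\|v\|_{L_+}^2+N^{3/2}\|v\|_{L_-}^2,$$
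and let $L_\pm'$ be the dual spaces. Hölder's inequality gives
$$\|vw\|_{L^2_{t,z}}\le\|v\|_{L_+}\|w\|_{L_-}.\tag2$$

**Lemma 5.** We have $\|UP_Nf\|_{Y_N}\lesssim\|P_Nf\|_2$ and
$$\|P_N\mathcal DF\|_{Y_N\cap L^\infty_tL^2_z}\lesssim\min\Big(N^{7/4}\|F\|_{L_+'},\ N^{1/4}\|F\|_{L_-'},\ N^{11/14}\|F\|_{L^{7/5}_{t,z}}\Big).\tag3$$

*Proof.* For the first estimate, scaling reduces us to $N=1$. The $TT^*$ operator is convolution on $\mathbb R^4$ with
$$G(t,z)=c\int e^{i(z\cdot\zeta+t\phi)}\psi(|\zeta|)^2d\zeta.$$
The Hessian $\begin{pmatrix}6\xi&2\eta^T\\2\eta&2\xi I\end{pmatrix}$ of $\phi$ has rank at least two for $\zeta\ne0$. Littman's decay estimate [L] for hypersurfaces with two nonvanishing principal curvatures gives $|G|\lesssim(1+|t|+|z|)^{-1}\le|x|^{-1}$.

On the support of the amplitude, $\partial_\xi\phi=3\xi^2+|\eta|^2\sim1$. Changing variables from $\xi$ to $\phi$ shows that $G(\cdot,x,\cdot)$ has bounded Fourier transform in $(t,y)$, uniformly in $x$.

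Let $\frac1p+\frac1q=\frac12$ with $2<p<\infty$. By interpolation, convolution with $G(\cdot,x,\cdot)$ maps $L^{q'}_{t,y}$ to $L^q_{t,y}$ with norm $O(|x|^{-2/p})$. The Hardy–Littlewood–Sobolev inequality in $x$ gives $\|UP_1f\|_{L^p_xL^q_{t,y}}\lesssim\|f\|_2$. This proves the first estimate.

Next, Lemma 4 and interpolation give
$$\|U(t)\Pi_KP_N\|_{L^{7/5}\to L^{7/2}}\lesssim(KN^2)^{-1/7}|t|^{-4/7}.$$
By $TT^*$ and Hardy–Littlewood–Sobolev in $t$, we get $\|U\Pi_KP_Nf\|_{L^{7/2}_{t,z}}\lesssim(KN^2)^{-1/14}\|f\|_2$. The derivative $\partial_x$ contributes a factor $K$, so summing over $K\le4N$ yields
$$\|UP_N\partial_xf\|_{L^{7/2}_{t,z}}\lesssim N^{11/14}\|f\|_2.$$

Duality now gives the $L^\infty_tL^2_z$ part of (3). It also gives the $Y_N$ part when the integral is taken over a fixed time interval.

We pass to the retarded integral by the Christ–Kiselev argument [CK, MR]. Let $\|\cdot\|$ be one of the three norms on $F$, and normalize $\|F\|=1$. All exponents in this norm are at most $a=16/9$. Hence $J\mapsto\|1_JF\|^a$ is superadditive on time intervals. Decompose $\{0<t'<t\}$ dyadically according to the continuous nondecreasing function $t\mapsto\|1_{(0,t)}F\|^a$. Generation $j$ consists of at most $2^j$ rectangles $J\times J'$, where the $J'$ are disjoint and $\|1_JF\|\le2^{-j/a}$. The exponents in $L_\pm$ exceed $2$, so the outputs can be summed in $\ell^2$. Generation $j$ therefore contributes a factor $O(2^{j/2-j/a})$, which is summable. Negative times are treated in the same way. ∎

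By dominated convergence, $P_N\mathcal DF$ is continuous in $L^2_z$ whenever the right side of (3) is finite.

## 3. The critical Cauchy problem

On a time interval $I$, set
$$\|u\|_{Z^s_r}=\big\|N^s\|P_Nu\|_{Y_N}\big\|_{\ell^r},\qquad Z_r=Z_r^{1/2},\qquad Z=Z_2 .$$
By (2) and Bernstein's inequality in $x$,
$$\|P_Nu\|_{L^4_{t,z}}\le\|P_Nu\|_{Y_N}\le N^{-1/2}\|u\|_{Z_\infty},\qquad \|P_Nu\|_{L^{16}_{t,z}}\lesssim N^{5/8}\|u\|_{Z_\infty}.\tag4$$
We take $Z_r(I)$ to be the Banach space of $u\in(L^4+L^{16})(I\times\mathbb R^3)$ with finite norm. The series $\sum P_Nu$ converges to $u$ in $L^4+L^{16}$, so cubic products can be expanded dyadically.

For $r<\infty$ and $u\in Z_r(I)$, the norm $\|u\|_{Z_r(J)}$ depends continuously on the endpoints of $J\subset I$. Minkowski's inequality gives $\sum_j\|u\|_{Z(J_j)}^{16}\le\|u\|_{Z(I)}^{16}$ for disjoint $J_j\subset I$. So if $\|u\|_{Z(I)}\le B$, then $I$ splits into at most $1+(B/\delta)^{16}$ intervals on which the norm is at most $\delta$.

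**Proposition 6.** For $s\ge0$ and $1\le r\le\infty$,
$$\Big\|N^s\|P_N\mathcal D(u_1u_2u_3)\|_{Y_N\cap L_t^\infty L_z^2}\Big\|_{\ell^r}\le C_s\sum_{i=1}^3\|u_i\|_{Z^s_r}\prod_{j\ne i}\|u_j\|_{Z_\infty}.\tag5$$

*Proof.* By symmetry, consider $v_j=P_{N_j}u_j$ with $N_1\le N_2\le N_3$. Only $N\lesssim N_3$ contributes. Normalize $\|u_1\|_{Z_\infty}=\|u_2\|_{Z_\infty}=1$. Then $\|v_j\|_{L_+}\le N_j^{1/4}$ and $\|v_j\|_{L_-}\le N_j^{-5/4}$ for $j=1,2$.

If $N\sim N_3$, we use (2) to get
$$N^{1/4}\|v_1v_2v_3\|_{L_-'}\le N^{1/4}\|v_1\|_{L_+}\|v_2\|_{L_+}\|v_3\|_{L_-}.$$
If $N\ll N_3$, then $N_2\sim N_3$, and we use
$$N^{7/4}\|v_1v_2v_3\|_{L_+'}\le N^{7/4}\|v_1\|_{L_+}\|v_2\|_{L_-}\|v_3\|_{L_-}.$$
In both cases (3) yields
$$\|P_N\mathcal D(v_1v_2v_3)\|_{Y_N\cap L^\infty_t L_z^2}\lesssim\Big(\frac N{N_3}\Big)^{7/4}\Big(\frac{N_1N_2}{N_3^2}\Big)^{1/4}\|v_3\|_{Y_{N_3}}.$$
Sum over $N_1,N_2$ and apply Young's inequality for sequences. ∎

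**Proof of Theorem 1.** Suppose $\|Uu_0\|_{Z_r(I)}\le\delta$, where $\delta$ is a small absolute constant. By (5), the map $u\mapsto Uu_0-\sigma\mathcal D(u^3)$ is a contraction on the ball of radius $2\delta$ in $Z_r(I)$. The fixed point is a Lipschitz function of $u_0$ with values in $Z_r\cap L_t^\infty\dot B^{1/2}_{2,r}$. It is continuous in time if $r<\infty$.

For $r<\infty$, the smallness condition holds for any $u_0$ once $I$ is short. Any two solutions lie in the contraction ball on a short interval, which gives uniqueness.

Suppose $\|u\|_{Z_r([0,T_+))}<\infty$, where $T_+$ is the maximal time. Applying (5) on $[t,T_+)$ shows that $U(-t)u(t)$ is Cauchy as $t\to T_+$. Hence $T_+=\infty$ and $u$ scatters forward. Negative times are the same.

Now let $u(t_0)\in H^s$ with $s\ge\frac12$, and let $\|u\|_{Z(I)}\le B$. Split $I$ into $C(B,s)$ intervals on which $\|u\|_Z$ is small in terms of $s$. On each of them, (5) shows that the free evolution from an endpoint is also small in $Z$. The Picard iterates therefore converge to $u$ in $Z$, and by (5) they stay bounded in $Z_2^0\cap Z_2^s$. Iterating over the intervals gives
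$$\|u\|_{Z^0_2(I)}+\|u\|_{Z^s_2(I)}+\|u\|_{L^\infty(I;H^s)}\le C(B,s)\|u(t_0)\|_{H^s}.\tag6$$
Continuity and scattering in $H^s$ follow from (5) as before. Applying (5) to differences on the same intervals gives Lipschitz dependence in $H^s$. This proves (a).

For (b), run the contraction with $r=\infty$ and $I=\mathbb R$. The constant in (5) does not depend on $r$. So if $u_0\in\dot B^{1/2}_{2,r}$, the iterates are bounded in $Z_r(\mathbb R)$ by $C\|u_0\|_{\dot B^{1/2}_{2,r}}$, and (a) applies. ∎

Mass and energy are conserved for $H^1$ solutions, by approximation with smooth data. Axisymmetry is preserved, by uniqueness.

**Lemma 7 (stability).** Let $0\in I$, $\|v\|_{Z(I)}\le B$ and $u_0\in\dot H^{1/2}$. Put $e=v-Uu_0+\sigma\mathcal D(v^3)$. If $\|e\|_{Z(I)}$ is small in terms of $B$, then the solution $u$ with data $u_0$ exists on $I$, and $\|u-v\|_{Z(I)}\le C(B)\|e\|_{Z(I)}$.

*Proof.* Split $I\cap[0,\infty)$ into $C(B)$ consecutive intervals $J_j$ with $\|v\|_{Z(J_j)}\le\delta$. Let $d_j=\|u-v\|_{Z(J_j)}$. As long as $u$ exists, (5) gives
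$$d_j\le\|e\|_{Z(I)}+C\sum_{i\le j}(\delta^2+d_i^2)d_i.$$
For small $\delta$, induction and a continuity argument give $d_j\le2^j\|e\|_{Z(I)}$. This bound also rules out blow-up. Negative times are the same. ∎

## 4. The energy space

Let $\|u\|_W=\|u\|_{Z^0_2}+\|u\|_{Z^1_2}$. By (4) and the Littlewood–Paley inequality, $\|u\|_{L^4_tW^{1,4}_z}\lesssim\|u\|_W$. Since $W^{1,4}(\mathbb R^3)\subset L^\infty$,
$$\|u\|_{L^{21/5}_{t,z}}^{21/5}\lesssim\|u\|_{L^\infty_tL^4_z}^{1/5}\|u\|_W^4.\tag7$$
For $\Lambda\ge1$, use (5) with $s=1$ at frequencies $N>\Lambda$, and the last bound in (3) at frequencies $N\le\Lambda$. This gives
$$\|\mathcal D(u_1u_2u_3)\|_Z\lesssim\Lambda^{-1/2}\prod_j\|u_j\|_W+\Lambda^2\|u_1u_2u_3\|_{L^{7/5}_{t,z}}.\tag8$$

**Lemma 8.** For each $A$ there are $\delta,B>0$ with the following property. Let $u$ be a solution on $I$ with $\|u\|_{L^\infty(I;H^1)}\le A$. If $|I|\le\delta$ or $\|u\|_{L^\infty(I;L^4)}\le\delta$, then $\|u\|_{Z(I)}\le B$.

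*Proof.* Choose $B$ so that free solutions with $H^1$ norm at most $A$ have $Z$ norm at most $B-2$. Let $J\subset I$ be a compact interval with $\|u\|_{Z(J)}\le B$. By (6), $\|u\|_{W(J)}\le C(A)$.

In either case $\|u\|_{L^{21/5}(J\times\mathbb R^3)}\to0$ as $\delta\to0$, uniformly in $u$ and $J$. This follows from Sobolev embedding in the first case and from (7) in the second. Take $\Lambda$ large and then $\delta$ small in (8). Duhamel's formula gives $\|u\|_{Z(J)}\le B-1$, and a continuity argument finishes the proof. ∎

In particular, solutions that stay bounded in $H^1$ are global.

We treat Theorems 2 and 3 together. Put $\mathcal E=E+M/2$ and $m=M(Q)$. The Pohozaev identities give $\|\nabla Q\|_2^2=3m$, $\|Q\|_4^4=4m$ and $E(Q)=m/2$. Let
$$\beta(f)=\frac{\|f\|_2\|\nabla f\|_2}{\sqrt3\,m}.$$
Define a class of data $\mathcal A$, a threshold $m_*$ and a translation group $\mathcal G$ as follows.

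- If $\sigma=-1$, let $\mathcal A=H^1$, $m_*=\infty$ and $\mathcal G=\mathbb R^3$.
- If $\sigma=1$, let $\mathcal A=\{f\in H^1\text{ axisymmetric}:\mathcal E(f)<m,\ \beta(f)<1\}$, $m_*=m$ and $\mathcal G=\mathbb R\times\{0\}$.

Part (i) of the next lemma is the usual energy-trapping argument; compare [HR].

**Lemma 9.** Let $\sigma=1$, $f\in H^1$ and $\beta(f)\le1$.

(i) $\mathcal E(f)\ge\frac16\|f\|_{H^1}^2$ and $\beta(f)\le\mathcal E(f)/m$.

(ii) If $\mathcal E(f)<m$, then $2\|\nabla_yf\|_2^2-\|f\|_4^4\ge2(1-\mathcal E(f)/m)\|\nabla_yf\|_2^2$.

*Proof.* The sharp Gagliardo–Nirenberg inequality [W] reads $\|f\|_4^4\le\frac43\beta\|\nabla f\|_2^2$, for all $f\in H^1$. Hence
$$E\ge\big(\tfrac12-\tfrac\beta3\big)\|\nabla f\|_2^2\ge\tfrac16\|\nabla f\|_2^2,\qquad \mathcal E^2\ge2ME\ge m^2\beta^2.$$
This proves (i).

For (ii), apply the same inequality to $f(\lambda x,y)$ with $\lambda^2=\|\nabla_yf\|_2^2/(2\|\partial_xf\|_2^2)$. This gives
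$$\|f\|_4^4\le2\alpha\|\nabla_yf\|_2^2,\qquad \alpha=\|f\|_2\|\partial_xf\|_2/m .$$
Let $\gamma=M\|\nabla_yf\|_2^2/m^2$. Then $\alpha^2+\gamma=3\beta^2\le3$ and
$$1>(\mathcal E/m)^2\ge2ME/m^2\ge\alpha^2+\gamma(1-\alpha).$$
If $\alpha\ge1$, then $\gamma\le2$ and the right side is at least $1+(\alpha-1)^2$, which is impossible. So $\alpha<1$, and the same inequality gives $\alpha\le\mathcal E/m$. ∎

For either sign, $\mathcal A$ is therefore invariant under the flow, $\mathcal E\ge\frac16\|\cdot\|_{H^1}^2$ on $\mathcal A$, and solutions with data in $\mathcal A$ are global.

**Proposition 10.** For every $e<m_*$,
$$S(e):=\sup\{\|u\|_{Z(\mathbb R)}:u(0)\in\mathcal A,\ \mathcal E(u(0))\le e\}<\infty.$$

Together with Theorem 1 and (6), this proves Theorem 2 for $s\ge1$. The last assertion of Theorem 2 follows from Lemma 7 and the density of $H^1$ in $H^s$.

It also proves Theorem 3. Scaling preserves $\beta$ and replaces $\mathcal E$ by $\lambda E+M/(2\lambda)$. The minimum over $\lambda$ is $\sqrt{2ME}<m$, so the data can be rescaled into $\mathcal A$.

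## 5. A compact solution

Suppose Proposition 10 is false. Then $e_c=\sup\{e:S(e)<\infty\}$ is less than $m_*$. It is positive by the small-data theory.

**Lemma 11.** Let $u_n$ be solutions with data in $\mathcal A$ such that
$$\limsup\mathcal E(u_n)\le e_c,\qquad\|u_n\|_{Z(\mathbb R)}\to\infty,\qquad\inf_n\|u_n(0)\|_4>0.$$
Infinite $Z$ norms are allowed. Then, after translations in $\mathcal G$, a subsequence of $u_n(0)$ converges in $H^1$ to an element of $\mathcal A$.

*Proof.* By Lions' vanishing lemma, a subsequence of translates $u_n(0,\cdot+z_n)$ converges weakly in $H^1$ and almost everywhere to some $\varphi\ne0$.

In the axisymmetric case the $y$-components of $z_n$ are bounded. Otherwise rotations would produce arbitrarily many disjoint balls, each carrying a fixed amount of mass. So we may take $z_n\in\mathcal G$, and then translate so that $z_n=0$.

Write $u_n(0)=\varphi+g_n$. The mass and $\|\nabla\cdot\|_2^2$ decouple by weak convergence, and $\|\cdot\|_4^4$ decouples by the Brezis–Lieb lemma. Thus
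$$\mathcal E(u_n)=\mathcal E(\varphi)+\mathcal E(g_n)+o(1).$$
If $\sigma=1$, then $\beta(\varphi)$ and $\limsup\beta(g_n)$ are at most $e_c/m<1$, so Lemma 9 applies to both pieces. For either sign, $\varphi$ and $g_n$ therefore lie in $\mathcal A$ for large $n$.

Suppose $\|g_n\|_{H^1}\ge c>0$ along a subsequence. Then $\mathcal E(\varphi),\mathcal E(g_n)\le e_c-c'$ for some $c'>0$ and all large $n$. Let $v$ and $w_n$ be the solutions with data $\varphi$ and $g_n$. They are uniformly bounded in $Z(\mathbb R)$. By (6) and (7), they are also bounded in $W$, in $L^\infty_tH^1$ and in $L^{21/5}(\mathbb R^4)$.

The equation bounds $\partial_tw_n$ in $L^\infty_tH^{-2}$. By the Arzelà–Ascoli and Rellich theorems, a subsequence converges to some $w$ in $C_{\rm loc}(\mathbb R;L^{21/5}_{\rm loc})$. Moreover, for each $t$,
$$w_n(t)\rightharpoonup w(t)\ \text{ in }H^1,\qquad w_n(t)^3\rightharpoonup w(t)^3\ \text{ in }L^2.$$
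Since $g_n\rightharpoonup0$, the limit satisfies $w=-\sigma\mathcal D(w^3)$. Fatou's lemma gives $w\in Z(\mathbb R)$. By uniqueness, $w=0$.

Approximating $v$ in $L^{21/5}(\mathbb R^4)$ by compactly supported functions now shows that $v^2w_n$ and $vw_n^2$ tend to zero in $L^{7/5}(\mathbb R^4)$. By (8),
$$(v+w_n)-Uu_n(0)+\sigma\mathcal D\big((v+w_n)^3\big)=3\sigma\mathcal D(v^2w_n+vw_n^2)\longrightarrow0\quad\text{in }Z(\mathbb R).$$
Lemma 7 then bounds $\|u_n\|_{Z(\mathbb R)}$, a contradiction. Hence $g_n\to0$ in $H^1$. ∎

**Proposition 12.** There are a nonzero solution $u$ with data in $\mathcal A$ and points $z(t)=(x(t),y(t))\in\mathcal G$ such that $\{u(t,\cdot+z(t)):t\ge0\}$ has compact closure $\mathcal K\subset\mathcal A$ in $H^1$.

*Proof.* Take $\delta,B$ from Lemma 8 with $A^2=6(e_c+1)$. Choose solutions $u_n$ with data in $\mathcal A$, $\mathcal E(u_n)\le e_c+\frac1n$ and $\|u_n\|_{Z(\mathbb R)}\ge n$. By Lemma 8, for large $n$ we may translate in time so that $\|u_n(0)\|_4\ge\delta$.

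Let $u$ be the solution whose initial value is the limit given by Lemma 11. Then $\mathcal E(u)\le e_c$, and Lemma 7 forces $\|u\|_{Z(\mathbb R)}=\infty$. By the symmetry $(t,x)\mapsto(-t,-x)$, we may assume that $\|u\|_{Z([0,\infty))}=\infty$.

The closed set $\mathcal C=\{t\ge0:\|u(t)\|_4\ge\delta\}$ contains $0$, and it is unbounded by Lemma 8. By Lemma 11, every sequence $u(t_n)$ with $t_n\in\mathcal C$ has a subsequence that converges after translations in $\mathcal G$.

We claim that the gaps of $\mathcal C$ have bounded length. Otherwise there are gaps $(a_n,b_n)$ with $b_n-a_n\to\infty$ such that translates of $u(b_n)$ converge to the initial value of a solution $v$. Continuous dependence gives $\|v(t)\|_4\le\delta$ for all $t\le0$. Thus $\|v\|_{Z((-\infty,0])}\le B$. Lemma 7 then bounds $\|u\|_{Z((-\infty,b_n])}$ uniformly for large $n$. This is impossible because $b_n\to\infty$.

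By the claim and continuity of the flow, every sequence $u(t_n)$ with $t_n\ge0$ has a subsequence that converges to an element of $\mathcal A$ after translations $z_n\in\mathcal G$. Consequently there are $\rho>0$ and $z(t)\in\mathcal G$ such that the ball $B(z(t),\rho)$ carries at least half the mass of $u(t)$. Along any such convergent subsequence, $z_n-z(t_n)$ must be bounded. This proves the proposition. ∎

## 6. Rigidity

Let $u$ be as in Proposition 12. In this section $t\ge0$, constants may depend on $u$, and repeated indices $j,k\in\{1,2\}$ are summed and refer to the $y$ variables.

### 6.1. Low $x$-frequencies

For $0<\kappa\le1$ define
$$q=1-\chi(D_x/\kappa),\qquad h=qu,\qquad\ell=u-q^2u,\qquad\omega(\kappa)=\sup_{t\ge0}\big\|\min(1,\kappa/|D_x|)\,u(t)\big\|_{H^1}.$$
The multipliers defining $\omega$ are uniformly bounded, commute with translations and tend strongly to zero. By compactness of $\mathcal K$, we have $\omega(\kappa)\to0$ as $\kappa\to0$. Also
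$$\|u-h\|_{H^1}+\|\ell\|_{H^1}\lesssim\omega(\kappa),\qquad\|\partial_x^{-1}h\|_2\le\omega(\kappa)/\kappa.\tag9$$

The next lemma uses the reduced Duhamel formula for compact solutions; compare [TVZ].

**Lemma 13.** Uniformly in $t\ge0$, $\ \|\nabla P_{\le1}\ell(t)\|_\infty+\|P_{>1}\ell(t)\|_\infty\lesssim\kappa$.

*Proof.* For $T>t$,
$$\Pi_KP_Nu(t)=U(t-T)\Pi_KP_Nu(T)+\sigma\int_t^TU(t-t')\Pi_KP_N\partial_x(u^3)(t')\,dt'.$$
Fix $K,N,t$. The operators $U(t-T)\Pi_KP_N:L^2\to L^\infty$ are uniformly bounded. By Lemma 4 and density, they tend strongly to zero as $T\to\infty$. The convergence is uniform on translates of $\mathcal K$, so the first term tends to zero in $L^\infty$.

Since $u$ is bounded in $H^1$, the function $u^3$ is bounded in $W^{1,1}$. Hence $\|P_N(u^3)\|_1\lesssim\min(1,N^{-1})$. The derivative $\partial_x$ contributes a factor $K$, and the bound in Lemma 4 has time integral $O(1)$. Therefore
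$$\|\Pi_KP_Nu(t)\|_\infty\lesssim K\min(1,N^{-1}).$$
The operator $1-q^2$ is uniformly bounded on $L^\infty$, and its symbol is supported in $|\xi|\le2\kappa$. Sum over $K\le4\kappa$, and use $\sum_{N\le1}N+\sum_{N>1}N^{-1}<\infty$. ∎

### 6.2. A transverse virial estimate

Define the transverse stress and its integral by
$$\theta_{jk}=2\,\partial_ju\,\partial_ku-\frac\sigma2\delta_{jk}u^4,\qquad\Theta(t)=\int_{\mathbb R^3}\theta(t,z)\,dz .$$

**Lemma 14.** Let $R\ge1$. Let $X:\mathbb R^2\to\mathbb R^2$ be smooth and bounded, with $|\nabla^iX|\le C_0R^{1-i}$ for $i=1,2,3$. For every interval $I\subset[0,\infty)$ of length $T$ and every $0<\kappa\le1$,
$$\Big|\frac1T\int_I\!\int\partial_kX_j(y)\,\theta_{jk}\,dz\,dt\Big|\lesssim_{C_0}\|X\|_\infty\Big(\frac{\omega(\kappa)}{\kappa T}+\kappa\Big)+\omega(\kappa)+\kappa+R^{-2}.\tag{10}$$

*Proof.* The operator $\Gamma=X\cdot\nabla_y+\frac12\operatorname{div}X$ is skew-symmetric and commutes with Fourier multipliers in $x$. Put
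$$\mathcal M(t)=\langle\partial_x^{-1}h,\Gamma h\rangle=\int(\partial_x^{-1}h)\,X\cdot\nabla_yh\,dz.$$
The second equality holds because $\int h\,\partial_x^{-1}h\,dx=0$. By (9),
$$|\mathcal M(t)|\lesssim\|X\|_\infty\,\omega(\kappa)/\kappa.\tag{11}$$

We have $\partial_x^{-1}h_t=-\Delta h-\sigma q(u^3)$. Hence
$$\mathcal M'=2\langle\partial_x^{-1}h_t,\Gamma h\rangle=-2\langle\Delta h,\Gamma h\rangle-2\sigma\langle u^3,\Gamma(u-\ell)\rangle .$$
Here $\langle\partial_x^2h,\Gamma h\rangle=0$ and $\langle u^3,\Gamma u\rangle=\frac14\int u^4\operatorname{div}X$. Integrating by parts in $y$ gives
$$\begin{aligned}\mathcal M'={}&\int\partial_kX_j\Big(2\,\partial_jh\,\partial_kh-\frac\sigma2\delta_{jk}u^4\Big)-\frac12\int h^2\,\Delta_y\operatorname{div}X\\&+\sigma\int u^3\ell\operatorname{div}X+2\sigma\int u^3X\cdot\nabla_y\ell.\end{aligned}$$
This computation is valid for solutions with smooth data. For fixed $\kappa$ and $X$, all terms in the last identity are continuous on $H^1$. So its time-integrated form holds for $u$ by continuous dependence.

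By (9), replacing $h$ by $u$ in the first integral costs $O(\omega(\kappa))$. The second integral is $O(R^{-2})$, and the third is $O(\omega(\kappa))$. In the fourth, split $\ell=P_{\le1}\ell+P_{>1}\ell$ and integrate by parts in the second piece. By Lemma 13, this integral is bounded by
$$\|Xu^3\|_1\|\nabla P_{\le1}\ell\|_\infty+\|\operatorname{div}_y(Xu^3)\|_1\|P_{>1}\ell\|_\infty\lesssim\kappa(\|X\|_\infty+1).$$
Integrate over $I$ and use (11). ∎

### 6.3. The focusing axisymmetric case

Here $y(t)=0$. Mass conservation gives $0\notin\mathcal K$, so $\inf_t\|\nabla_yu(t)\|_2>0$ by compactness. Lemma 9(ii) then gives $\operatorname{tr}\Theta(t)\ge c>0$.

Take $X=y\,\chi(|y|/R)$. By compactness, the left side of (10) is at least $c/2$ for all large $R$. The right side can be made arbitrarily small by choosing $R$ large, then $\kappa$ small, then $T$ large. This contradiction proves Proposition 10 for $\sigma=1$.

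### 6.4. A vector field adapted to a finite set

The following is a smooth, finite version of a construction from [ACP].

**Lemma 15.** Let $\mathcal P\subset\mathbb R^2$ have at most $n$ points, and let $R>0$. There is a smooth $V:\mathbb R^2\to\mathbb R^2$ with
$$\operatorname{div}V\ge1\ \text{ on }\mathcal P,\qquad\|V\|_\infty\le CR\sqrt n,\qquad|\nabla^iV|\le CR^{1-i}\quad(i=1,2,3),$$
where $C$ is absolute.

*Proof.* Order the plane by declaring $p\preceq p'$ if $|p_2'-p_2|\le p_1'-p_1$. A chain lies on a $1$-Lipschitz graph $y_2=g(y_1)$. An antichain lies on a $1$-Lipschitz graph $y_1=g(y_2)$.

Remove from $\mathcal P$ chains with at least $\sqrt n$ points until none is left. This takes at most $\sqrt n$ steps. Group the remaining points by the length of the longest remaining chain that ends at them. This gives at most $\sqrt n$ antichains. So $\mathcal P$ is covered by at most $\sqrt n$ graphs of each type.

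Consider the graphs $g_i$ of the first type. Pointwise rearrangement preserves the Lipschitz bound, so we may assume $g_1\le g_2\le\cdots$. Define the $1$-Lipschitz functions
$$\tilde g_1=g_1,\qquad\tilde g_{i+1}=\max(g_{i+1},\tilde g_i+4R).$$
The strips $\{|y_2-\tilde g_i(y_1)|\le2R\}$ have disjoint interiors. By induction, the first $i$ strips cover $\{g_i-2R\le y_2\le\tilde g_i+2R\}$. Hence their union contains every disc of radius $R$ centred on one of the original graphs.

Let $b(s)=\max(-2R,\min(s,2R))$ and
$$f_2(y)=\sum_ib\big(y_2-\tilde g_i(y_1)\big).$$
Then $|f_2|\le2R\sqrt n$. Almost everywhere, $|\partial_1f_2|\le1$ and $\partial_2f_2$ is the indicator function of the union of the strips.

Construct $f_1$ from the graphs of the second type by exchanging the coordinates. Then $\partial_1f_1+\partial_2f_2\ge1$ almost everywhere within distance $R$ of $\mathcal P$. Let $V$ be the convolution of $(f_1,f_2)$ with a standard nonnegative mollifier supported in the disc of radius $R$. ∎

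### 6.5. The defocusing case

Now $\sigma=-1$. Compactness and $0\notin\mathcal K$ give
$$c\,\mathrm{Id}\le\tfrac12\|u(t)\|_4^4\,\mathrm{Id}\le\Theta(t)\le C\,\mathrm{Id}$$
as symmetric matrices.

**Step 1: the averaged stress is nearly constant.** Write $\Theta_J$ for the average of $\Theta$ over an interval $J\subset[0,\infty)$. We use the Hilbert–Schmidt norm and inner product on matrices. Let
$$\gamma=\lim_{L\to\infty}\sup_{|J|\ge L}|\Theta_J|.$$
Choose intervals $I_n$ with $|I_n|\to\infty$ and $\Theta_{I_n}\to\bar\Theta$, where $|\bar\Theta|=\gamma$. Then $\bar\Theta$ is symmetric and $\bar\Theta\ge c\,\mathrm{Id}$.

Fix $0<\varepsilon<1$. From now on, implicit constants depend only on $u$. Choose $\tau\ge1$ such that $|\Theta_J|^2\le\gamma^2+\varepsilon^2$ whenever $|J|=\tau$. Shorten each $I_n$ by less than $\tau$, so that it is the union of a family $\mathcal J_n$ of $k_n$ consecutive intervals of length $\tau$. We still have $\Theta_{I_n}\to\bar\Theta$. Expanding the square gives
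$$\frac1{k_n}\sum_{J\in\mathcal J_n}|\Theta_J-\bar\Theta|^2\le\gamma^2+\varepsilon^2-2\langle\Theta_{I_n},\bar\Theta\rangle+\gamma^2=\varepsilon^2+o(1).\tag{12}$$

**Step 2: the vector field.** For $J=[t_J,t_J+\tau]$, put $p_J=y(t_J)$. The image of $[0,\tau]\times\mathcal K$ under the flow is compact in $H^1$. So there is $R_0\ge1$, independent of $J$ and $n$, such that
$$\int_{|y-p_J|>R_0}|\theta(t,z)|\,dz\le\varepsilon\qquad(t\in J).\tag{13}$$
Put $R=R_0/\varepsilon$ and $T_n=|I_n|$, and note that $k_n\le T_n$. Let $V$ be the field given by Lemma 15 for the points $\{p_J:J\in\mathcal J_n\}$ and this $R$. Set $X=\bar\Theta^{-1}V$.

Then $X$ satisfies the hypotheses of Lemma 14 with $C_0$ depending only on $u$. Moreover
$$\|X\|_\infty\lesssim R\sqrt{T_n},\qquad\partial_kX_j(p_J)\,\bar\Theta_{jk}=\operatorname{div}V(p_J)\ge1 .$$

**Step 3: the lower bound.** We have $|\nabla X|\lesssim1$ everywhere. On the disc $|y-p_J|\le R_0$ we also have $|\nabla X(y)-\nabla X(p_J)|\lesssim R_0/R=\varepsilon$. By (13),
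$$\frac1\tau\int_J\!\int\partial_kX_j\,\theta_{jk}\,dz\,dt=\partial_kX_j(p_J)(\Theta_J)_{jk}+O(\varepsilon)\ge1-C|\Theta_J-\bar\Theta|-C\varepsilon .$$
Average over $J\in\mathcal J_n$, and use (12) with the Cauchy–Schwarz inequality. For large $n$ this gives
$$\frac1{T_n}\int_{I_n}\!\int\partial_kX_j\,\theta_{jk}\,dz\,dt\ge1-C\varepsilon.\tag{14}$$

**Step 4: the upper bound.** Apply (10) with $\kappa=\kappa_n=\varepsilon/(R\sqrt{T_n})$. The left side of (14) is at most
$$C\Big(\frac{R^2}{\varepsilon}\,\omega(\kappa_n)+\varepsilon+\omega(\kappa_n)+\kappa_n+R^{-2}\Big).$$
Let $n\to\infty$ with $\varepsilon$ and $R$ fixed. Then $\kappa_n\to0$ and $\omega(\kappa_n)\to0$. Since $R^{-2}\le\varepsilon$, we obtain $1\le C\varepsilon$ with $C$ independent of $\varepsilon$. This is false for small $\varepsilon$.

This proves Proposition 10 for $\sigma=-1$, and completes the proofs of Theorems 2 and 3. ∎
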